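\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\Gamma}
\newcommand{\F}{\mathcal F}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ddb}{i\partial\overline\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Dicritical points in compact surfaces]{Dicritical points of Levi-flat hypersurfaces in compact complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp lower bound for the number of dicritical singularities of a real analytic Levi-flat hypersurface tangent to a holomorphic foliation of a compact complex surface. It follows that a real analytic Levi-flat hypersurface in the projective plane has a dicritical singularity unless its singular set has dimension two.
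\end{abstract}

\maketitle

\section{Introduction}

Singular Levi-flat hypersurfaces have a well developed local theory \cite{BG,Br,CLN,L2,SS,PSS}. Their global geometry is mostly understood under additional integrability assumptions \cite{L1,FMR,Sc}. A basic global question is whether infinitely many leaves must pass through a common point, that is, whether a dicritical singularity must exist. Lebl \cite{L1} proved this for algebraic hypersurfaces of $\PP^n$ whose singular set has dimension less than $2n-2$. It also holds for real analytic hypersurfaces tangent to a foliation of $\PP^n$, $n\ge 3$, see \cite{FMR}. Neither argument applies to real analytic hypersurfaces of $\PP^2$, which need not be algebraic \cite{AR}. For a hypersurface $\G$ tangent to a foliation $\F$ of a compact surface with $c_1(N_\F)^2>0$, Beltr\'an, Fern\'andez-P\'erez and Neciosup \cite{BFN} found a dicritical point assuming that $\G$ contains all the singularities of $\F$. They asked whether this assumption can be removed.

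Our main result (Theorem \ref{Main}) removes it and also counts the dicritical points: with natural multiplicities, there are at least $c_1(N_\F)^2/4$ of them. Generic pencils of plane curves give equality. We then show that every real analytic Levi-flat hypersurface in $\PP^2$ has either a dicritical point or a point where its Levi foliation ramifies (Theorem \ref{Plane}). This extends Lebl's theorem in the plane to the real analytic category, and it excludes immersed real analytic Levi-flat hypersurfaces (Corollary \ref{PlaneCor}). The case of an empty singular set is the planar counterpart of the theorem of Lins Neto \cite{LN}; see \cite[Problem 5.2]{DS} and the survey \cite{Sh}.

\section{Levi-flat hypersurfaces in complex surfaces}

\subsection{Singular points and Segre varieties}
A {\it real analytic hypersurface} in a complex surface $X$ is a closed set $\G$ of dimension three which is locally the zero set of a real analytic function. It may have parts of smaller dimension. Let $\G^*$ be the set of points near which $\G$ is a real analytic submanifold of dimension three. The set $\G\setminus\G^*$ is semianalytic of dimension at most two. We write
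$$K=\overline{\G^*},\qquad \G_{sing}=K\setminus\G^*.$$
The hypersurface is {\it Levi-flat} if near each point of $\G^*$ it has the form $\{\im F=0\}$ with $F$ holomorphic and $dF\neq0$. The level curves of $F$ in $\G^*$ are the {\it leaves}. In this case every point of $K$ lies on a germ of a complex curve contained in $K$, see \cite[\S 5]{L2}.

A {\it branch} of $\G$ at $p\in K$ is a three-dimensional irreducible component of the germ $(\G,p)$. The point $p$ is {\it dicritical} if $\G$ contains infinitely many irreducible germs of complex curves through $p$. In coordinates centred at $p$, a branch has a real defining function $\rho(z,\overline z)$ whose complexification $\rho(z,\overline w)$ is irreducible. The sets $Q_w=\{z:\rho(z,\overline w)=0\}$ are its {\it Segre varieties}. We use the following criterion.

\begin{theorem}[Pinchuk, Shafikov, Sukhov \cite{PSS}]\label{Crit}
A branch of a Levi-flat hypersurface is dicritical at the origin if and only if $\rho(z,0)\equiv0$.
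\end{theorem}

\subsection{Foliations and first integrals}
A holomorphic foliation $\F$ of $X$ is given locally by holomorphic $1$-forms $\omega$ with isolated zeros. These forms generate the conormal bundle $N_\F^*$, whose dual is $N_\F$. We say that $\G$ is {\it tangent} to $\F$ if the forms $\omega$ vanish on the leaves of $\G^*$. A branch is tangent to at most one germ of foliation. A {\it first integral} is a nonconstant function $f$ with $df\wedge\omega=0$.

\begin{theorem}[Cerveau, Lins Neto \cite{CLN}]\label{CL}
If $\G$ is tangent to $\F$, then $\F$ has a meromorphic first integral near every point of $K$.
\end{theorem}

By a {\it star} we mean a semianalytic germ of pure dimension one at $0\in\C$. It consists of finitely many arcs issuing from the origin, which are disjoint and real analytic away from it.

\begin{lemma}\label{Star}
Let $\G$ be tangent to $\F$ and let $q\in K$. Suppose that in coordinates centred at $q$ the foliation has a first integral $f=z_2$, or $f=z_1^az_2^b$ with coprime $a,b\ge1$. Then $K=f^{-1}(\gamma)$ near $q$, where $\gamma$ is a star with an even number of arcs.
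\end{lemma}

\begin{proof}
Let $f=z_2$ and work in a small bidisc. The set $\gamma'$ of those $c$ for which the disc $\{z_2=c\}$ lies in $\G$ is real analytic of dimension at most one. By analyticity $\G^*\subset f^{-1}(\gamma')\subset\G$. Hence $K=f^{-1}(\gamma)$, where $\gamma$ is the set of nonisolated points of $\gamma'$. A real analytic curve has an even number of half-branches at each point.

Let $f=z_1^az_2^b$. The nonzero level curves of $f$ in a bidisc are connected. By the first case, $K\setminus f^{-1}(0)$ is a union of such curves. This set is dense in $K$ and $f$ is open, so $K=f^{-1}(\gamma)$ near $q$ for some set $\gamma$. The traces of $K$ on discs transverse to the two axes are, up to scaling, the preimages of $\gamma$ under $t\mapsto t^a$ and $t\mapsto t^b$. Thus $\gamma$ is a star, say with $\nu$ arcs, and both $a\nu$ and $b\nu$ are even. Hence $\nu$ is even.
\end{proof}

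A star $\gamma$ with $2m$ arcs is {\it standard} if $\gamma=\{\im G=0\}$ for a holomorphic germ $G$ with $G(0)=0$. Such a germ has order $m$.

\begin{lemma}\label{Standard}
Let $\gamma$ be a star with $2m$ arcs.
\begin{itemize}
\item[(a)] For any $b\ge1$, the star $\gamma$ is standard if and only if its preimage under $t\mapsto t^b$ is standard.
\item[(b)] If $G_1$ and $G_2$ both define $\gamma$ as above, then $G_1=h\circ G_2$, where $h$ is a germ of a biholomorphism with real Taylor coefficients.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $G$ defines $\gamma$, then $G(t^b)$ defines the preimage. Conversely, let $G$ define the preimage, so that $G$ has order $bm$. The germ $\widetilde G(s)=\sum_{t^b=s}G(t)$ has order $m$ and is real on $\gamma$. The star $\{\im\widetilde G=0\}$ has $2m$ arcs and contains $\gamma$, so it equals $\gamma$.

(b) Choose the coordinate so that $G_2=t^m$. Then $G_1=\sum c_kt^k$ is real on all the rays $\arg t=\pi j/m$. Hence every $c_k$ is real, and $c_k=0$ unless $m$ divides $k$. Moreover $c_m\ne0$.
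\end{proof}

\subsection{Nondicritical points with a small singular set}
The next lemma is needed only in Section 5. For an irreducible germ with an isolated singularity it follows from \cite{L2} and Theorem \ref{CL}. Cutting the Segre varieties with a transverse line is a device of \cite{SS}.

\begin{lemma}\label{Local}
Let $\G$ be Levi-flat and let $p\in K$ be nondicritical. If $\G_{sing}$ has dimension at most one near $p$, then near $p$ the hypersurface $\G$ is tangent to a foliation with a holomorphic first integral.
\end{lemma}

\begin{proof}
Let $p=0$ and let $\rho$ be the product of the defining functions of the branches. By Theorem \ref{Crit} we have $\rho(z,0)\not\equiv0$, and we may assume that $\rho(z,0)$ does not vanish identically on the $z_2$-axis. Since $\overline{\rho(z,\overline w)}=\rho(w,\overline z)$, the function $\rho(z,(0,\tau))$ is regular in $\tau$. Let $P(z,\tau)$ be its Weierstrass polynomial, and put
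$$\gamma=\{\tau:\rho((0,\overline\tau),(0,\tau))=0\}.$$
This is a real analytic set of dimension at most one.

Let $a\in\G^*$ be close to $0$. In a fixed small bidisc, $Q_a$ is a finite branched covering of the $z_1$-disc. The function $\rho(z,\overline w)$ vanishes when $z$ and $w$ lie on the local leaf through $a$. Hence this leaf lies in an irreducible component $S$ of $Q_a$, and $\rho(z,\overline w)=0$ for all $z,w\in S$. The curve $S$ contains a point $(0,\overline\tau)$, where $\tau\to0$ as $a\to0$. Therefore
\begin{equation}\label{root}
P(a,\tau)=0\quad\text{for some }\tau\in\gamma.
\end{equation}

Let $\pi:(V,o)\to(\C^2,0)$ be a finite Galois covering by a normal surface germ over which $P$ splits. The roots $\tau_j$ of $P$ are holomorphic on $V$ and vanish at $o$. They are nonconstant because $P(z,0)\not\equiv0$.

Consider the Milnor fibration of $\tau_j$ over a punctured disc \cite{Le}. Its total space is connected since $V$ is normal. So the components of the fibres form a connected covering of the punctured disc, of some degree $r_j$. Consequently $\tau_j=\sigma_j^{r_j}$, where $\sigma_j$ extends holomorphically to $o$ and has connected Milnor fibres.

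By \eqref{root}, the set $\widehat K=\pi^{-1}(K)$ is covered near $o$ by the curves $\sigma_j^{-1}(0)$ and finitely many connected real analytic $3$-manifolds $\sigma_j^{-1}(I)$, where $I$ is an open arc issuing from $0$. Each of these manifolds either lies in $\pi^{-1}(\G)$, and then in $\widehat K$, or meets $\pi^{-1}(\G)$ in dimension at most two. Call a {\it sheet} any germ $\sigma^{-1}(\overline I)\subset\widehat K$ in which $\sigma$ is a nonconstant holomorphic function vanishing at $o$. Since $\widehat K$ has pure dimension three and the maps $\sigma_j$ are open, $\widehat K$ is a finite union of sheets.

We claim that $d\sigma\wedge d\sigma'=0$ for any two sheets. Their intersection has dimension at least two. Indeed, either $\sigma$ and $\sigma'$ vanish on a common curve, or the map $(\sigma,\sigma')$ is finite and the intersection is mapped onto the germ of $\overline I\times\overline{I'}$. By the hypothesis on $\G_{sing}$, the intersection contains a point $q$ with $\pi(q)\in\G^*$. Write $\G=\{\im F=0\}$ near $\pi(q)$. The function $F\circ\pi$ is real on both sheets, hence locally constant on the level curves of $\sigma$ and $\sigma'$ which fill them. So $d(F\circ\pi)\wedge d\sigma$ and $d(F\circ\pi)\wedge d\sigma'$ vanish on real hypersurfaces accumulating at $q$, and thus identically near $q$. The claim follows.

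The Galois group permutes the sheets. The product of the conjugates of one $\sigma$ is therefore a nonconstant holomorphic function on $(\C^2,0)$ which is constant on the leaves of $\G^*$.
\end{proof}

\section{An inequality for line bundles of one-forms}

The following proposition is modelled on Bogomolov's theorem on invertible subsheaves of $\Omega^1$ \cite{Bo}. The proof borrows the Chern--Weil argument of Hitchin and Simpson for Higgs bundles \cite{Hi,Si}. In our situation their equation becomes a scalar equation of the type considered in \cite{KW}, and we seek a solution which blows up on $K$, in the manner of \cite{LoN}. The algebra of Step 1 is that of transversely projective structures, see \cite{LP}.

\begin{prop}\label{Ineq}
Let $Y$ be a connected compact K\"ahler surface, $L$ a holomorphic line bundle with a nonzero holomorphic map $L\to\Omega^1_Y$, and $K\subset Y$ a nonempty compact set. Suppose that $K$ is covered by connected open sets $U_j$ with nonconstant holomorphic functions $F_j$ such that
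\begin{itemize}
\item[(i)] $K\cap U_j=\{\im F_j=0\}$;
\item[(ii)] $dF_j$ is the image of a holomorphic frame $e_j$ of $L$ over $U_j$;
\item[(iii)] near each point of $K\cap U_j\cap U_k$ we have $F_j=h\circ F_k$, where $h$ is a local biholomorphism which is real on the real axis.
\end{itemize}
Then $c_1(L)^2\le0$.
\end{prop}

The functions $F_j$ are allowed to have critical points, so $K$ may be singular.

\begin{proof}
Put $\Omega=Y\setminus K$ and fix a K\"ahler form $\kappa$. For a $(1,1)$-form $\eta$ define $\Lambda\eta$ by $\eta\wedge\kappa=(\Lambda\eta)\kappa^2$. We write $\Delta v=\Lambda(\ddb v)$ and $|\nabla v|^2=\Lambda(i\partial v\wedge\overline\partial v)$. Functions are integrated against $\kappa^2$. We proceed in four steps.

\smallskip

{\bf Step 1. A Chern form.}
Let $e$ be a local holomorphic frame of $L$ and $\omega$ its image in $\Omega^1_Y$. Consider pairs $(\alpha,\beta)$ of smooth local $1$-forms which change into $(\alpha-d\lambda/\lambda,\ \beta/\lambda)$ when $e$ is replaced with $\lambda e$. Thus $\alpha$ is a connection form for $L^{-1}$. Put
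$$\Phi_1=d\omega+\alpha\wedge\omega,\qquad \Phi_2=d\alpha+\omega\wedge\beta,\qquad \Phi_3=d\beta-\alpha\wedge\beta,$$
and $T(\alpha,\beta)=-\Phi_2^2-2\Phi_1\wedge\Phi_3$. The forms $T$ and $\Phi_1\wedge\beta$ do not depend on the frame, and
\begin{equation}\label{CW}
T(\alpha,\beta)=-(d\alpha)^2-2d(\Phi_1\wedge\beta).
\end{equation}
If the pair is smooth on all of $Y$, it follows that $\int_YT=4\pi^2c_1(L)^2$.

Let $g$ be a smooth section of $L$, represented by a function which changes into $g/\lambda$. Set
\begin{equation}\label{gauge}
\alpha'=\alpha+g\omega,\qquad \beta'=\beta+dg-g\alpha-\tfrac12g^2\omega.
\end{equation}
Direct differentiation gives $\Phi_1'=\Phi_1$, $\Phi_2'=\Phi_2+g\Phi_1$ and $\Phi_3'=\Phi_3-g\Phi_2-\frac12g^2\Phi_1$. Hence $T(\alpha',\beta')=T(\alpha,\beta)$. Note also that applying \eqref{gauge} with $g_1$ and then with $g_2$ is the same as applying it with $g_1+g_2$.

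A {\it weight} is a smooth real local function $u$ which changes into $u-\log|\lambda|^2$. It defines the forms
$$\Theta_u=\ddb u,\qquad S_u=ie^u\omega\wedge\overline\omega,\qquad E_u=\Theta_u-S_u,\qquad T_u=T(\partial u,e^u\overline\omega).$$
For the pair $(\partial u,e^u\overline\omega)$ the form $\Phi_1$ has type $(2,0)$, and we have $\Phi_2=iE_u$, $\Phi_3=e^u\overline\Phi_1$ and $\partial S_u=i\Phi_1\wedge\beta$. So \eqref{CW} reads
\begin{equation}\label{T}
T_u=E_u^2-2e^u\Phi_1\wedge\overline\Phi_1=\Theta_u^2-2\,\ddb S_u.
\end{equation}
A real $(1,1)$-form of zero trace has nonpositive square. Therefore
\begin{equation}\label{sign}
\Lambda E_u=0\quad\Longrightarrow\quad T_u\le0.
\end{equation}

\smallskip

{\bf Step 2. A model weight.}
We may assume that the covering is finite. Put $y_j=\im F_j$. On $U_j\setminus K$ consider the weight which equals $-\log(2y_j^2)$ in the frame $e_j$. It satisfies
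$$\Theta=S=\frac{i\,dF_j\wedge d\overline F_j}{2y_j^2}.$$
In the situation of (iii) we have $e_j=h'(F_k)e_k$. Since $h$ is real on the real axis,
$$\frac{(\im h(x+iy))^2}{y^2|h'(x+iy)|^2}=1+y^2a_1,\qquad \frac{y\,h'(x+iy)}{\im h(x+iy)}=1+ya_2,$$
with smooth $a_1$ and $a_2$. So near $K$ two of our weights differ by $y_k^2$ times a smooth function. Likewise, the sections of $L$ given by $-i/y_j$ in the frames $e_j$ differ by smooth sections.

A partition of unity subordinate to the sets $U_j$ and $\Omega$ now gives a weight $u_0$ and a section $g$ on $\Omega$ with the following property. Near each point of $K$, in a frame $e_j$ and with $F=F_j$, $y=y_j$,
\begin{equation}\label{model}
u_0=-\log(2y^2)+y^2a,\qquad g=-i/y+s,
\end{equation}
where $a$ and $s$ are smooth across $K$. The forms associated with $u_0$ will carry the index $0$.

Apply \eqref{gauge} to $\alpha=\partial u_0=i\,dF/y+\partial(y^2a)$ and $\beta=e^{u_0}d\overline F$. If $s=0$, then $\alpha'=\partial(y^2a)$, and modulo smooth forms
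$$\beta'\equiv\frac{d\overline F}{2y^2}+\frac{dF-d\overline F}{2y^2}-\frac{dF}{y^2}+\frac{dF}{2y^2}=0.$$
A further transformation with a smooth $s$ preserves smoothness. Hence $(\alpha',\beta')$ extends smoothly to $Y$, and so does $T_0$. Since $K$ has measure zero,
\begin{equation}\label{total}
\int_\Omega T_0=4\pi^2c_1(L)^2.
\end{equation}

Fix a smooth weight $\varphi$ on $Y$ and define $\delta>0$ on $\Omega$ by $u_0=\varphi-\log(2\delta^2)$. Near $K$ the function $\delta$ is $|y|$ times a smooth positive function. Put
$$b=\Lambda S_0\ge0,\qquad r=\Lambda E_0.$$
By \eqref{model} we have $b=(2+o(1))|\nabla y|^2/y^2$ as $\delta\to0$. Near a point $q\in K$, the \L{}ojasiewicz inequality gives $|\nabla y|\gtrsim|F-F(q)|^\theta\ge|y|^\theta$ with $\theta<1$. Hence $b\to\infty$ as $\delta\to0$. Also $b\lesssim\delta^{-2}$, and $\int_\Omega b=\infty$ because $K$ has points where $dF\ne0$. Since $y$ is pluriharmonic, we obtain near $K$
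\begin{equation}\label{logd}
\Delta\log\delta=(-\tfrac12+o(1))b,\qquad|\nabla\log\delta|^2=(\tfrac12+o(1))b,\qquad|\ddb\log\delta|\lesssim b,
\end{equation}
and, again by \eqref{model},
\begin{equation}\label{err}
|r|\lesssim|E_0|\lesssim|\nabla y|^2+y^2\lesssim\delta^2b.
\end{equation}
In particular $r$ is bounded on $\Omega$. Finally, for small $\varepsilon$,
\begin{equation}\label{shell}
\int_{\{\varepsilon/2\le\delta\le4\varepsilon\}}b\lesssim\varepsilon^{-1}.
\end{equation}
To see this, integrate the identity $\Delta\sqrt{y^2+\varepsilon^2}=\varepsilon^2(y^2+\varepsilon^2)^{-3/2}|\nabla y|^2$ against a fixed cut-off function in $U_j$. After integration by parts the left side stays bounded. So the integral of $|\nabla y|^2$ over $\{|y|\lesssim\varepsilon\}$ is locally $O(\varepsilon)$, which gives \eqref{shell}.

\smallskip

{\bf Step 3. A weight of zero trace.}
For $u=u_0+v$ the condition $\Lambda E_u=0$ is
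\begin{equation}\label{pde}
\Delta v=b(e^v-1)-r.
\end{equation}
We construct a smooth solution on $\Omega$ with $|v|\lesssim\delta^{7/4}$ near $K$.

Fix $\mu>\sup|r|$. Since $\int_\Omega b=\infty$, there is a smooth function $b_1$ with compact support in $\Omega$ such that $0\le b_1\le b$ and the mean value of $b_1$ over $Y$ is $2\mu$. Solve $\Delta G=\mu-b_1/2$ on $Y$, and add a constant so that $G\le-1$. Then
$$\Delta G+r\ge-b/2\ge b(e^G-1),\qquad \Delta(-G)+r\le b/2\le b(e^{-G}-1).$$
So $G$ is a subsolution and $-G$ is a supersolution of \eqref{pde}. Let $\varepsilon_k\to0$ be regular values of $\delta$. The method of sub- and supersolutions gives a solution $v_k$ on $\{\delta>\varepsilon_k\}$ with zero boundary values and $|v_k|\le\max|G|$.

Put $w=A\delta^{7/4}$ with $A\ge1$. By \eqref{logd} we have $\Delta w=(\frac{21}{32}+o(1))bw$, so $\Delta w\le\frac34bw$ near $K$. Put also $w'=-\log(1+w)$. Then $\Delta w'\ge-\Delta w/(1+w)$, and therefore
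$$\Delta w-b(e^w-1)\le-\frac{bw}{4},\qquad \Delta w'-b(e^{w'}-1)\ge\frac{bw}{4(1+w)}.$$
By \eqref{err} there is $\varepsilon_0>0$, independent of $A$, such that on $\{\delta\le\varepsilon_0\}$ we have $b>0$, the function $w$ is a supersolution, and $w'$ is a subsolution. Choose $A$ so that $\log(1+w)\ge\max|G|$ on $\{\delta=\varepsilon_0\}$. The maximum principle gives $w'\le v_k\le w$ on $\{\varepsilon_k\le\delta\le\varepsilon_0\}$. By interior elliptic estimates, a subsequence of $v_k$ converges to the required solution $v$.

\smallskip

{\bf Step 4. Integration.}
Let $\eta$ be a fixed cut-off function of $\delta/\varepsilon$ which equals $1$ on $\{\varepsilon\le\delta\le2\varepsilon\}$ and is supported in $\{\varepsilon/2\le\delta\le4\varepsilon\}$. On its support $|\nabla\eta|^2\lesssim b$ by \eqref{logd}, and $|\Delta v|\lesssim\varepsilon^{7/4}b$ by \eqref{pde} and \eqref{err}. Integration by parts and \eqref{shell} give
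\begin{equation}\label{grad}
\int\eta^2|\nabla v|^2\lesssim\int\bigl(v^2|\nabla\eta|^2+\eta^2|v\Delta v|\bigr)\lesssim\varepsilon^{5/2}.
\end{equation}
We have $\ddb(i\partial v\wedge\overline\partial v)=-(\ddb v)^2$. Hence the second expression in \eqref{T} shows that $T_u-T_0=\ddb\Psi$, where
$$\Psi=2vE_0-2(e^v-1-v)S_0-i\partial v\wedge\overline\partial v.$$
Near $K$ we have $|\Psi|\lesssim\delta^{7/2}b+|\nabla v|^2$.

Let $\chi_\varepsilon=\chi(\delta/\varepsilon)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. By \eqref{logd}, $|\ddb\chi_\varepsilon|\lesssim\varepsilon^{-2}$. From \eqref{shell} and \eqref{grad} we obtain
$$\Bigl|\int\chi_\varepsilon(T_u-T_0)\Bigr|=\Bigl|\int\ddb\chi_\varepsilon\wedge\Psi\Bigr|\lesssim\varepsilon^{-2}\varepsilon^{5/2}\longrightarrow0.$$
By \eqref{sign}, $T_u\le0$. Therefore $\int_\Omega T_0\le0$, and \eqref{total} completes the proof.
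\end{proof}

\section{Counting dicritical singularities}

Let $\G$ be tangent to $\F$ and let $p$ be a dicritical point of $\G$. Only finitely many germs of complex curves through $p$ lie in $\G\setminus\G^*$, and all other curves in $\G$ are invariant by $\F$. Hence $p$ is a singular point of $\F$ with no holomorphic first integral. By Theorem \ref{CL} there is a first integral $g/h$, where $g$ and $h$ are coprime and vanish at $p$. We define the {\it multiplicity} of $p$ by
$$e_p=\min\dim_\C\mathcal O_p/(g,h)\ge1,$$
the minimum being taken over all such first integrals. For example, the vertex of the cone $|z_1|=|z_2|$ has multiplicity one.

\begin{theorem}\label{Main}
Let $\G$ be a real analytic Levi-flat hypersurface in a connected compact complex surface $X$, tangent to a holomorphic foliation $\F$. Then
\begin{equation}\label{Bezout}
c_1(N_\F)^2\le4\sum_pe_p,
\end{equation}
where the sum is over the dicritical points of $\G$. In particular, if $c_1(N_\F)^2>0$, then $\G$ has a dicritical point.
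\end{theorem}

\begin{proof}
We may assume that $c_1(N_\F)^2>0$. Then $X$ is projective \cite[Chapter IV]{BHPV}. Line bundles and divisors are written additively. The proof has four steps.

\smallskip

{\bf Step 1. Resolution.}
At each singular point of $\F$ in $K$ choose a first integral. We take it holomorphic when this is possible, and otherwise of the form $g/h$ with minimal $\dim\mathcal O_p/(g,h)$. Blow up over these points until the chosen functions become holomorphic maps to $\PP^1$ whose level curves have normal crossings along the exceptional set. We obtain $\pi:Y\to X$. Let $N^*$ be the conormal bundle of the induced foliation on $Y$, and let $\widetilde K$ be the closure of $\pi^{-1}(\G)^*$. Then $\pi(\widetilde K)=K$.

At every $q\in\widetilde K$ Lemma \ref{Star} applies. It gives a monomial first integral $f_q$ and a star $\gamma_q$ with $2m_q$ arcs such that $\widetilde K=f_q^{-1}(\gamma_q)$ near $q$. In particular, an irreducible invariant curve which meets $\widetilde K$ is contained in it.

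A point $p\in K$ without a holomorphic first integral is dicritical for $\G$. Indeed, the connected curve $\pi^{-1}(p)$ meets $\widetilde K$ and has a component which is not invariant. So $\widetilde K$ meets a noninvariant component at some point $q$. The function $f_q$ is nonconstant on this component. Hence infinitely many of the curves $\{f_q=c\}$, $c\in\gamma_q$, cross it, and their images pass through $p$.

The next two steps prove that
\begin{equation}\label{claim}
(N^*-Z)^2\le0\quad\text{for every effective divisor $Z$ with invariant support.}
\end{equation}

\smallskip

{\bf Step 2. Compact curves in $\widetilde K$.}
Put $\phi_q=f_q^{m_q}$. The order of $\phi_q$ along a component of $f_q^{-1}(0)$ is half the number of arcs in the trace of $\widetilde K$ on a transverse disc. At points of $\widetilde K\setminus f_q^{-1}(0)$ near $q$ this trace is a smooth curve. It follows that the local divisors $\dv\phi_q-(\dv\phi_q)_{red}$ patch to an effective divisor $R$ on $Y$, supported by invariant curves in $\widetilde K$. It also follows that for a compact irreducible invariant curve $C\subset\widetilde K$, the order $m_C$ of $\phi_q$ along $C$ is the same for all $q\in C$ and all local branches of $C$.

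Near $q$ the bundle $N^*-R$ is generated by the closed form $d\phi_q$. The ratio of two closed forms defining the same foliation is constant on its leaves. So the transition functions of $N^*-R$ are locally constant on $C$, and
\begin{equation}\label{flat}
(N^*-R)\cdot C=0.
\end{equation}
Similarly, the functions $\phi_q$, $q\in C$, define a divisor $M_C$ in a neighbourhood of $C$. Their ratios are locally constant on $C$, so $M_C\cdot C=0$.

Let $C_1,\dots,C_n$ be distinct compact irreducible invariant curves in $\widetilde K$. Near $C_j$ the divisor $M_{C_j}-\sum m_{C_i}C_i$ is effective and does not contain $C_j$. Hence $(\sum m_{C_i}C_i)\cdot C_j\le0$ for all $j$. A symmetric matrix with nonnegative off-diagonal entries which sends a positive vector to a nonpositive one is negative semidefinite. Thus
\begin{equation}\label{neg}
W^2\le0\quad\text{for every divisor $W$ supported by invariant curves in $\widetilde K$.}
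\end{equation}

\smallskip

{\bf Step 3. Proof of \eqref{claim}.}
Let $\Sigma$ be the set of points $q\in\widetilde K$ for which $\gamma_q$ is not standard. Smooth real analytic arcs are standard. Therefore, by Lemma \ref{Standard}(a), near any $q\in\widetilde K$ the set $\Sigma$ is either empty or equal to $f_q^{-1}(0)$. So $\Sigma$ is empty or a compact invariant curve.

Suppose that $\Sigma\neq\varnothing$ and put $M=\sum_{C\subset\Sigma}m_CC$. Near a component $C$ of $\Sigma$ we have $M=M_C$, and all other irreducible invariant curves are disjoint from $\Sigma$. So $M$ has zero intersection with every compact invariant curve. Together with \eqref{flat} this gives $M^2=0$ and $(N^*-Z)\cdot M=0$. The class of the effective divisor $M$ is not zero, and \eqref{claim} follows from the Hodge index theorem.

Suppose now that $\Sigma=\varnothing$. Write $\gamma_q=\{\im G_q=0\}$ and put $F_q=G_q\circ f_q$. Near $q$ we have $\widetilde K=\{\im F_q=0\}$, and $dF_q$ generates $N^*-R$. Every holomorphic first integral at a point $q'\in\widetilde K$ is a function of $f_{q'}$. So by Lemma \ref{Standard}(b) the functions $F_q$ satisfy condition (iii) of Proposition \ref{Ineq}.

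Write $Z=Z_1+Z_2$, where $Z_1$ is supported in $\widetilde K$ and $Z_2$ is disjoint from $\widetilde K$. The bundle $L=N^*-R-Z_2$ maps to $\Omega^1_Y$ and coincides with $N^*-R$ near $\widetilde K$. Proposition \ref{Ineq} gives $L^2\le0$. We have $N^*-Z=L+W$ with $W=R-Z_1$. By \eqref{flat} $L\cdot W=0$, and by \eqref{neg} $W^2\le0$. This proves \eqref{claim}.

\smallskip

{\bf Step 4. The contribution of a dicritical point.}
We have $N^*=\pi^*N_\F^*+D_0$, where the effective exceptional divisor $D_0$ is the divisor of zeros of the pulled back defining forms. Fix a dicritical point $p$ with its first integral $g/h$ and a defining form $\omega$. In this paragraph and the next, all divisors are supported in $\pi^{-1}(p)$, and $D_0$ stands for its part over $p$.

Locally $g\circ\pi=sg_1$ and $h\circ\pi=sh_1$, where $g_1$ and $h_1$ have no common zeros. The functions $s$ define an effective divisor $B$ with $B^2=-e_p$. Write $h\,dg-g\,dh=\ell\omega$ with $\ell$ holomorphic, and let $P$ be the exceptional part of $\dv(\ell\circ\pi)$. Both $B$ and $P$ are exceptional parts of divisors of holomorphic functions, namely of a generic combination of $g$ and $h$, and of $\ell$. Hence $B\cdot E\le0$ and $P\cdot E\le0$ for every component $E$ of $\pi^{-1}(p)$. The identity
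$$(\ell\circ\pi)\,\pi^*\omega=s^2(h_1dg_1-g_1dh_1)$$
shows that $D_0\ge2B-P$, with equality along the noninvariant components. Write $2B-P=D_p-D'$, where $D_p$ and $D'$ are effective and have no common components. Then $D_p\le2B$, and $D_0-D_p$ is effective with invariant support. Moreover,
\begin{equation}\label{local}
D_p^2=2B\cdot D_p-P\cdot D_p+D'\cdot D_p\ge2B\cdot D_p\ge4B^2=-4e_p.
\end{equation}

Over the other centres of $\pi$ there is a holomorphic first integral, so all exceptional curves there are invariant. Thus \eqref{claim} applies to $Z=D_0-\sum_pD_p$, where $D_0$ is again the whole divisor. It gives
$$0\ge\Bigl(\pi^*N_\F^*+\sum_pD_p\Bigr)^2=c_1(N_\F)^2+\sum_pD_p^2.$$
Now \eqref{Bezout} follows from \eqref{local}.
\end{proof}

The constant in \eqref{Bezout} cannot be improved. Let $G$ and $H$ be generic homogeneous polynomials of degree $k$ on $\C^3$. The pencil $G/H$ defines a foliation of $\PP^2$ with $N_\F=\mathcal O(2k)$. The hypersurface $\{|G|=|H|\}$ is tangent to it and has exactly $k^2$ dicritical points, each of multiplicity one.

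\section{Levi-flat hypersurfaces in the projective plane}

A foliation of degree $d$ on $\PP^2$ has normal bundle $\mathcal O(d+2)$. So a Levi-flat hypersurface tangent to it has at least $(d+2)^2/4$ dicritical points, counted with multiplicity. We now drop the assumption that a foliation is given.

A point $p\in K$ is a {\it ramification point} if some branch of $\G$ at $p$ is not tangent to any germ of a holomorphic foliation. Such points were exhibited by Brunella \cite{Br}. Different branches at a point which is not a ramification point may be tangent to different foliations.

\begin{theorem}\label{Plane}
Every real analytic Levi-flat hypersurface $\G\subset\PP^2$ has a dicritical point or a ramification point. If $\G$ has no dicritical point, then $\G_{sing}$ has dimension two.
\end{theorem}

We recall two classical results. The domain of existence of a meromorphic function over a Stein manifold is Stein \cite{KS}. A connected unramified domain over $\PP^n$ which is locally Stein is either Stein or equal to $\PP^n$ \cite{Fu,Ta}. We use them in a variant of the extension argument of Lins Neto \cite{LN}.

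\begin{proof}[Proof of Theorem \ref{Plane}]
Suppose that $\G$ has no ramification points. Choose a branch $\G_0$ at some point, and affine coordinates in which its foliation is $dz_2-s_0\,dz_1=0$ for a meromorphic germ $s_0$. Let $W$ be the connected component containing $s_0$ of the \'etal\'e space of germs of meromorphic functions on $\PP^2$. By the first of the results just recalled, $W$ is a locally Stein unramified domain over $\PP^2$. Let $\widehat K\subset W$ be the set of germs $s$ such that $dz_2-s\,dz_1=0$ is tangent to a branch of $\G$ at the base point of $s$.

Each $p\in K$ has a connected neighbourhood $U$ in which the branches $\G_j$ at $p$ and their foliations $\F_j$ are defined. Every branch at a point of $U$ is contained in some $\G_j$. So the part of $\widehat K$ over $U$ is a finite union of sets of the following form: the germs of $\F_j$ at the points of $\overline{\G_j^*}\cap U$. It follows that $\widehat K$ is compact, and that each of its points lies on a germ of a complex curve contained in $\widehat K$. A strictly plurisubharmonic function on $W$ could not attain its maximum on $\widehat K$. Hence $W$ is not Stein, and so $W=\PP^2$. Thus $s_0$ is rational and defines a foliation $\F$ of $\PP^2$.

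Locally let $\G=\{\rho=0\}$, and let $\xi$ be a holomorphic vector field with isolated zeros which generates $\F$. Denote by $\G'$ the set of points whose local orbit under $\xi$ lies in $\G$. It does not depend on the choice of $\xi$, and it is given by the equations $\xi^j\overline\xi{}^k\rho=0$, $j,k\ge0$. All these functions extend holomorphically to a common complex neighbourhood, so locally finitely many of them suffice. Therefore $\G'$ is a real analytic subset of $\G$. It is invariant by $\F$ and contains $\G_0^*$, so it is a Levi-flat hypersurface tangent to $\F$. By Theorem \ref{Main} it has a dicritical point, which is also dicritical for $\G$.

If $\G$ has no dicritical point, it must therefore have a ramification point. By Lemma \ref{Local}, the set $\G_{sing}$ has dimension two at that point.
\end{proof}

Both alternatives occur. The cone $\{|z_1|=|z_2|\}$ has one singular point in $\PP^2$, and this point is dicritical. The algebraic hypersurface containing the lines $z_0+tz_1+t^2z_2=0$, $t\in\mathbb R$, has no dicritical points \cite{L1}.

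\begin{cor}\label{PlaneCor}
\begin{itemize}
\item[(a)] A real analytic Levi-flat hypersurface in $\PP^2$ with finitely many singular points has a dicritical point.
\item[(b)] No closed real analytic $3$-manifold admits a real analytic immersion into $\PP^2$ as a Levi-flat hypersurface.
\end{itemize}
\end{cor}

\begin{proof}
Part (a) is a special case of Theorem \ref{Plane}. The image of an immersion as in (b) is locally a finite union of nonsingular real analytic Levi-flat hypersurfaces. It is therefore a real analytic Levi-flat hypersurface with neither dicritical points nor ramification points, which contradicts Theorem \ref{Plane}.
\end{proof}

\end{document}
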